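\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\p}{\partial}
\newcommand{\Hall}{\mathrm{Hall}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sU}{\mathsf{U}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]

\title[Chiral bosons for truncated interacting insulators]{Chiral bosons and perfect conduction for truncated interacting topological insulators}
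\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that when two interacting insulators with different Hall conductances meet along a curve, the system has at least as many low-energy states as a free chiral boson, and the interface is a perfect conductor for almost every small gate voltage. The bulk phases are assumed gapped and stable. Their Hall conductances may be fractional, and the interactions and disorder at the interface are arbitrary. The proof derives the edge current algebra from the microscopic Hamiltonian and converts it into entropy.
\end{abstract}

\maketitle

\section{Introduction}

A Hall insulator does not conduct in its interior, yet it conducts along its boundary, however that boundary is cut. For independent electrons this is a theorem. The bulk-edge correspondence \cite{Hat93,KRS02} forces edge spectrum into the bulk gap. Bols--Werner \cite{BW22} showed that absolutely continuous spectrum fills the gap when the edge is straight, and Drouot--Shapiro--Zhu \cite{DSZ24} extended this to curved interfaces. Recent work treats mobility gaps \cite{BY26} and $\Z_2$ indices on curves \cite{DSZ26}. These results all concern one-particle operators.

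Electrons interact, however, and the fractional Hall effect exists only because they do. The accepted picture of an interacting edge is due to Wen \cite{Wen90} and Fr\"ohlich--Kerler \cite{FK91}. The charge density along the edge obeys a Kac--Moody algebra whose level is the Hall conductance, so that the edge carries a \emph{chiral boson}. In a sample of size $L$, this boson has about $e^{c\sqrt{LE}}$ states of energy below $E$, and it transports charge without resistance.

On the mathematical side, the bulk Hall conductance of interacting systems is well understood \cite{HM15,BBDF20,KS20}, but much less is known about the edge. Kapustin--Sopenko \cite{KS20} showed that the Hall conductance is locally computable. This rules out a gapped interface between different Hall phases, without telling how many low-energy states appear or whether they conduct. Antinucci--Mastropietro--Porta \cite{AMP18} and Mastropietro--Porta \cite{MP22} constructed the edge theory by renormalization, for weak interactions and translation-invariant edges.

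In this paper we derive the current algebra from assumptions on the bulk alone, for curved interfaces with arbitrary interactions and disorder. We deduce that the low-energy partition function dominates that of the chiral boson, with the predicted constant, and that the interface generically has a non-zero Drude weight.

\subsection{Setup} We consider fermions on $\Z^2$ with finitely many orbitals per site. Let $q_x$ be the number of fermions at $x$, and set $Q_F=\sum_x F(x)q_x$. Unless stated otherwise, all observables and states are gauge invariant. Let $\mathcal A_{x,R}$ be the algebra of observables supported within distance $R$ of $x$, and
\[
\|B\|_{x,p}=\|B\|+\sup_{R\ge0}\,(1+R)^p\operatorname{dist}(B,\mathcal A_{x,R}).
\]

\begin{definition}[Locality]\label{def:local}
A family of observables $(B_x)$ is \emph{almost local} if $\|B_x\|_{x,p}\le C_p$ for all $x$ and $p$. A \emph{Hamiltonian} is a formal sum $H=\sum_x h_x$ with $h_x=h_x^*\in\mathcal A_{x,r}$ and $\|h_x\|\le J$.
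\end{definition}

The chemical potential is included in $H$. For $Y\subset\Z^2$, let $\p Y$ be the set of sites of $Y$ with a neighbor outside $Y$.

\begin{definition}[Insulator]\label{def:ins}
An \emph{insulator} is a Hamiltonian $H$ with a state $\omega$ that is:
\begin{itemize}
\item[(i)] \emph{Gapped:} there is $\gamma>0$ such that $\omega(B^*[H,B])\ge\gamma\big(\omega(B^*B)-|\omega(B)|^2\big)$ for all local $B$.
\item[(ii)] \emph{Stable:} for every self-adjoint almost local family with $\omega(B_x^2)=0$ for all $x$, there are $\varepsilon,C>0$, depending on the family only through the bounds $C_p$, such that for all states $\varphi$ and finite sets $Y$,
\begin{equation}\label{eq:stable}
\sum_{x\in Y}(\varphi-\omega)(h_x-\varepsilon B_x)\ge -C|\p Y|.
\end{equation}
\end{itemize}
\end{definition}

Condition (i) says that the GNS Hamiltonian, still written $H$, has a simple eigenvalue $0$ with eigenvector $\Omega_\omega$, and no other spectrum below $\gamma$. Condition (ii) is a Peierls condition. It says that $\omega$ remains a ground state under small perturbations that annihilate it, so it excludes first-order transitions. In Appendix~\ref{app:stable} we verify it for weakly interacting band insulators, such as the Haldane--Hubbard model at weak coupling, and for the vacuum.

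\begin{definition}[Hall conductance]\label{def:hall}
Let $\Lambda_a$ be the characteristic function of $\{x_a>0\}$ and $I_x^a=i[h_x,Q_{\Lambda_a}]$. With $H^{-1}$ the reduced resolvent, the Hall conductance of an insulator is
\[
\sigma_\Hall=2\sum_{x,y}\operatorname{Im}\big\langle H^{-1}I^1_x\Omega_\omega,\ H^{-1}I^2_y\Omega_\omega\big\rangle .
\]
\end{definition}

This is the Kubo formula; the sum converges absolutely by \eqref{eq:sigmaK} below. For independent electrons it reduces to the formula in \cite{DSZ24}, and $2\pi\sigma_\Hall\in\Z$. We never use quantization.

\subsection{Truncation of bulk systems} Fix two insulators $(H_\pm,\omega_\pm)$, one of which may be the vacuum. Let $\gamma$ be the smaller of their gaps, and set
\[
\sigma=\sigma_\Hall(H_+)-\sigma_\Hall(H_-).
\]
Fix a domain $\sU$ with smooth connected boundary and closure in $(-1,1)^2$. For $L\in\mathbb N$, our sample is $\Bb=[-L,L]^2\cap\Z^2$. We set $U=L\sU$, $\Bb_+=\Bb\cap U$, $\Bb_-=\Bb\setminus U$, and we write $P$ for the length of $\p U$. We also fix a gate profile $\Phi(x)=\Phi_0(x/L)$, with real $\Phi_0\in C_c^\infty((-1,1)^2)$.

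\begin{definition}[Interface Hamiltonian]\label{def:int}
An \emph{interface Hamiltonian} with gate voltage $\lambda$ is
\[
\hH=\sum_{x\in\Bb}h_x-\lambda Q_\Phi ,
\]
where the $h_x$ are as in Definition~\ref{def:local} and supported in $\Bb$, and where $h_x=h_x^\pm$ for $x\in\Bb_\pm$, with at most $JL$ exceptional sites.
\end{definition}

The exceptional terms are arbitrary and can sit anywhere. They may describe a rough edge, strong interactions along it, or impurities. The gate matters only in Theorem~\ref{thm:3}; elsewhere the reader may take $\lambda=0$.

Let $E_0$ be the lowest eigenvalue of $\hH$ on the Fock space over $\Bb$, and let $\Omega$ be any normalized ground state with a definite number of particles. In Theorems~\ref{thm:1} and~\ref{thm:2}, we only count states with that same number of particles. Constants never depend on $L$, on $\lambda$, on $\Omega$, or on the exceptional terms.

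\subsection{Main results} Throughout we assume:
\begin{itemize}
\item[(a)] $(H_\pm,\omega_\pm)$ are insulators with distinct Hall conductances: $\sigma\neq0$.
\item[(b)] $\hH$ is an interface Hamiltonian with $|\lambda|\le\lambda_0$, where $\lambda_0>0$ is the constant of Lemma~\ref{lem:few}.
\end{itemize}

Our first result is the many-body form of gap filling.

\begin{theorem}\label{thm:1}
There are $c,C>0$ such that the number $\mathcal N(E)$ of eigenvalues of $\hH$ in $[E_0,E_0+E]$, counted with multiplicity, satisfies
\[
\mathcal N(E)\ge \exp\big(c\sqrt{LE}\,\big),\qquad C/L\le E\le cL .
\]
\end{theorem}

In particular there is an excited or degenerate state within $O(1/L)$ of $E_0$. Taking $E$ to be a small multiple of $LT^2$ also gives $\log\Tr e^{-(\hH-E_0)/T}\ge c'LT$ for $C'/L\le T\le c'$. This is the free energy of a one-dimensional conductor of length $L$.

To identify the constant, we need a velocity. It comes from the Drude weight, the part of the conductivity that is concentrated at zero frequency. Let $s(x)$ be the arclength coordinate of the point of $\p U$ nearest to $x$, with $U$ on the left of $\p U$. Fix a smooth cutoff $\eta$, equal to $1$ near $\p\sU$ and supported in a thin tubular neighborhood of it. The Fourier modes of the edge are the real functions $F_n,G_n$ given by
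\[
F_n(x)+iG_n(x)=\eta(x/L)\,e^{2\pi i n s(x)/P},\qquad n\ge1.
\]

\begin{definition}[Drude weight]\label{def:drude}
Given an interface Hamiltonian and a ground state for each $L$, set
\[
\Ee_\delta(F)=2\big\|(\hH-E_0)^{1/2}\,\mathbf 1_{[0,\delta]}(\hH-E_0)\,Q_F\Omega\big\|^2,\qquad
D=\sup_{n\ge1}\ \lim_{\delta\to0}\ \limsup_{L\to\infty}\ \frac{\Ee_\delta(F_n)+\Ee_\delta(G_n)}{4\pi^2n^2/P}.
\]
\end{definition}

Here $\pi\Ee_\delta(F)$ is the dissipative Kubo response to the field $\nabla F$, integrated over frequencies in $[-\delta,\delta]$. The denominator is $\oint(|F_n'|^2+|G_n'|^2)\,ds$. Thus a wire whose conductivity has a term $\pi D$ times a Dirac mass at zero frequency has Drude weight $D$. Insulating and diffusive wires have $D=0$, and a wire with $D>0$ is called a \emph{perfect conductor}.

\begin{theorem}\label{thm:2}
Let $v=D/|\sigma|$. For every $\beta>0$,
\begin{equation}\label{eq:main}
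\liminf_{L\to\infty}\ \Tr\, e^{-\beta P(\hH-E_0)}\ \ge\ \prod_{n\ge1}\frac1{1-e^{-2\pi\beta vn}} ,
\end{equation}
where the right side is $+\infty$ if $D=0$.
\end{theorem}

The right side is the partition function of a free chiral boson with velocity $v$. As $\beta\to0$, its logarithm behaves like $\pi/(12\beta v)$, which is Cardy's formula \cite{Car86} with central charge $1$. The two sides agree for the ideal edge, one branch of free fermions with linear dispersion of slope $v_F$, for which $|\sigma|=1/2\pi$ and $D=v_F/2\pi$.

Theorem~\ref{thm:2} shows that an edge whose rescaled partition function stays bounded is a perfect conductor. Our last result shows that perfect conduction is generic in any case.

\begin{theorem}\label{thm:3}
The Drude weight is finite. Suppose moreover that $\Phi_0$ is not constant on $\p\sU$ and that the $h_x$ do not depend on $\lambda$. Then $D>0$ for almost every $\lambda\in[-\lambda_0,\lambda_0]$.
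\end{theorem}

This is our substitute for the absolutely continuous spectrum of \cite{BW22,DSZ24}, with the gate voltage in the role of the energy.

\subsection{Strategy} Charge in the bulk can only fluctuate at frequencies above $\gamma$. We therefore isolate the edge by averaging in time. Fix $0<\delta\le\gamma$ and a real even Schwartz function $w$ such that $\hw(E)=\int w(t)e^{iEt}dt$ takes values in $[0,1]$, equals $1$ on $[-\delta/2,\delta/2]$ and vanishes outside $(-\delta,\delta)$. With $\tau_t(B)=e^{it\hH}Be^{-it\hH}$, set
\[
\overline B=\int w(t)\tau_t(B)\,dt,\qquad A_F=\overline{Q_F},\qquad W(F)=e^{iA_F}.
\]
Since $\overline B\,\Omega=\hw(\hH-E_0)B\Omega$, we have
\begin{equation}\label{eq:DD}
\DD(F):=\langle\Omega,[A_F,[\hH,A_F]]\Omega\rangle=2\|(\hH-E_0)^{1/2}A_F\Omega\|^2,\qquad \Ee_{\delta/2}(F)\le\DD(F)\le\Ee_\delta(F).
\end{equation}

We say that a real function $F\in C^2(\R^2)$ has \emph{scale} $\ell\in[1,L]$ if it is supported in a square $\square\subset[-L,L]^2$ of side $2\ell$ and $|\nabla^jF|\le C_0\ell^{-j}$ for $j\le 2$. Constants may depend on $C_0$ and $w$. The operators $Q_F$ commute with each other. Their time averages obey the Kac--Moody relations instead.

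\begin{proposition}[Current algebra]\label{prop:alg}
There are numbers $\nu_x\ge0$ with $\sum_{x\in\Bb}\nu_x\le CL$ and the following property. Let $F,G$ have scale $\ell$, with the same square $\square$, and set $\varsigma=\sigma\oint_{\p U}F\,dG$. Then
\[
\big\|\big(i[A_F,A_G]-\varsigma\big)\Omega\big\|+\big\|W(F)W(G)\Omega-e^{i\varsigma/2}W(F+G)\Omega\big\|\le \frac C{\sqrt\ell}+\frac C\ell\Big(\sum_{x\in\square}\nu_x\Big)^{1/2}.
\]
In particular, for $\ell=L$ the right side is $O(L^{-1/2})$.
\end{proposition}

The second ingredient is that the operators $W(F)$ cost little energy.

\begin{proposition}[Energy]\label{prop:en}
\begin{itemize}
\item[(i)] If $f_1,\dots,f_M$ are real Lipschitz functions whose supports are more than $2r$ apart, then $\sum_j\DD(f_j)\le CL\max_j\|\nabla f_j\|_\infty^2$.
\item[(ii)] If $f_1,\dots,f_n$ have scale $\ell$, then $\|[A_{f_1},[\dots,[A_{f_n},\hH]\dots]]\|\le C_n\ell^{2-n}$.
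\end{itemize}
\end{proposition}

The point of (i) is the factor $L$. The size of the sample would give $L^2$, but only $O(L)$ sites are excited.

Theorems~\ref{thm:1} and~\ref{thm:2} follow by applying random operators $W(F)$ to $\Omega$. By Proposition~\ref{prop:en} the resulting mixed state has low energy. By Proposition~\ref{prop:alg} it has large entropy, because no vector is nearly invariant under two unitaries that anticommute. Theorem~\ref{thm:3} can be proved right away.

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Take $\delta=\gamma$. By \eqref{eq:DD} and Proposition~\ref{prop:en}(i), $\Ee_{\gamma/2}(F_n)+\Ee_{\gamma/2}(G_n)\le Cn^2/L$ with $C$ independent of $n$. Hence $D<\infty$.

Since $\Phi$ is not constant on $\p U$, there are $n$ and $F\in\{F_n,G_n\}$ such that $\varsigma=\sigma\oint F\,d\Phi\ne0$. This number does not depend on $L$. The function $E_0(\lambda)$ is concave. Outside a finite set of $\lambda$, it is an analytic eigenvalue of locally constant multiplicity. For such $\lambda$, let $\Pi$ be its eigenprojection. Perturbation theory gives
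\[
\Pi Q_\Phi\Omega=-E_0'\,\Omega,\qquad \chi_L(\lambda):=-E_0''=2\|(\hH-E_0)^{-1/2}(1-\Pi)Q_\Phi\Omega\|^2 .
\]
The first identity shows that $\langle A_F\Omega,\Pi A_\Phi\Omega\rangle$ is real. So for any $\delta\in(0,\gamma]$, Proposition~\ref{prop:alg} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:CS}
|\varsigma|-O(L^{-1/2})\le 2\big|\operatorname{Im}\langle A_F\Omega,(1-\Pi)A_\Phi\Omega\rangle\big|\le\sqrt{\Ee_\delta(F)\,\chi_L(\lambda)} .
\end{equation}
By Lemma~\ref{lem:few}(i), $-E_0'=\langle\Omega,Q_\Phi\Omega\rangle$ varies by at most $CL$ over $[-\lambda_0,\lambda_0]$. Therefore $\int\chi_L\,d\lambda\le CL$. By Fatou's lemma, $\chi(\lambda)=\liminf_L\chi_L(\lambda)/L$ is finite for almost every $\lambda$. For such $\lambda$, \eqref{eq:CS} gives $\limsup_L L\Ee_\delta(F)\ge\varsigma^2/\chi(\lambda)$. The right side does not depend on $\delta$, so $D>0$.
\end{proof}

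Section~\ref{sec:few} bounds the number of bulk excitations, and Section~\ref{sec:alg} proves the two propositions. Sections~\ref{sec:count} and~\ref{sec:boson} prove Theorems~\ref{thm:1} and~\ref{thm:2}.

\subsection{Remarks} For weakly interacting Chern insulators, Appendix~\ref{app:stable} makes the theorems unconditional, with interactions of any strength at the edge. For fractional Hall states, Definition~\ref{def:ins} is a hypothesis. It is expected to hold, but we know of no short-range lattice model for which even the gap has been proved. Inequality \eqref{eq:main} should in general be strict, since an edge may carry additional modes.

Several ideas are borrowed. Slowly varying gauge transformations were used as trial states by Lieb--Schultz--Mattis \cite{LSM61}. The time filter goes back to \cite{HW05}, and its use for charge operators to \cite{BBDF20,KS20}. Inequality \eqref{eq:CS} is of the type studied in \cite{PS91}. That an anomaly and a finite susceptibility force a Drude weight is known in physics; see \cite{ES21}. The constant in \eqref{eq:main} relies on the theorem of Giovannetti--Holevo--Mari on Gaussian channels \cite{GHM15}.

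\subsection{Open problems}

\subsubsection{The spectral type} We do not show that the many-body Hamiltonian of an infinite edge has absolutely continuous spectrum. We do not know whether $\sigma\ne0$ suffices for this.

\subsubsection{The chiral central charge} One expects a bound like \eqref{eq:main} for phases that have a thermal Hall conductance but $\sigma=0$. Our method needs a conserved charge and does not see them.

\subsubsection{The mobility gap} Definition~\ref{def:ins} allows bulk disorder only as long as the gap stays open. An interacting analog of \cite{BY26} would require new ideas.

\section{Few excitations in the bulk}\label{sec:few}

We write $F_x=F(x)$. Let $w_1(t)=-\operatorname{sgn}(t)\int_{|t|}^\infty w$, so that $B-\overline B=\int w_1(t)\tau_t(i[\hH,B])\,dt$. Set
\[
j_{xy}=i[h_x,q_y],\qquad k_{xy}=\int w_1(t)\tau_t(j_{xy})\,dt .
\]
These vanish for $|x-y|>r$. Since $h_x$ commutes with the total charge and the gate commutes with $Q_F$,
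\begin{equation}\label{eq:K}
i[\hH,A_F]=\sum_{x,y}(F_y-F_x)\,\overline{j_{xy}},\qquad K_F:=Q_F-A_F=\sum_{x,y}(F_y-F_x)\,k_{xy}.
\end{equation}
Likewise $\sum_z q_z=\sum_z\overline{q_z}$ commutes with every observable $B$, so for any site $x$,
\begin{equation}\label{eq:shift}
[Q_F,B]=\sum_z(F_z-F_x)[q_z,B],\qquad [A_F,B]=\sum_z(F_z-F_x)[\overline{q_z},B].
\end{equation}

A superscript $\pm$ denotes the same object built on $\Z^2$ from $H_\pm$ instead of $\hH$. Let $\Omega_\pm$ be the GNS vector of $\omega_\pm$. Because $\hw$ vanishes on $[\gamma,\infty)$, bulk time averages create no excitations:
\begin{equation}\label{eq:eig}
\overline{B}^{\pm}\Omega_\pm=\omega_\pm(B^\pm)\,\Omega_\pm .
\end{equation}

The families we use are \emph{admissible}: they are obtained from $q_x$ and $h_x$ by finitely many of the operations listed in Appendix~\ref{app:loc}, namely products, time averages and sums of commutators. Lemma~\ref{lem:compare} says that such families are almost local and that
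\begin{equation}\label{eq:compare}
\sum_\pm\sum_{x\in\Bb_\pm}\|B_x-B_x^\pm\|\le CL .
\end{equation}

\begin{lemma}\label{lem:few}
There is $\lambda_0>0$, independent of $w$, such that for $|\lambda|\le\lambda_0$:
\begin{itemize}
\item[(i)] $\big|\langle\Omega,Q_\Phi\Omega\rangle-\sum_\pm\sum_{x\in\Bb_\pm}\Phi_x\,\omega_\pm(q_x)\big|\le CL$.
\item[(ii)] If $(B_x)$ is admissible and self-adjoint, and $B_x^\pm\Omega_\pm=0$ for $x\in\Bb_\pm$, then
\[
\sum_{x\in\Bb}|\langle\Omega,B_x\Omega\rangle|\le CL.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi$ be the state $\Omega$, extended by the vacuum outside $\Bb$. Set
\[
e_\pm=\sum_{x\in\Bb_\pm}(\varphi-\omega_\pm)(h_x^\pm),\qquad g_\pm=\sum_{x\in\Bb_\pm}\Phi_x(\varphi-\omega_\pm)(q_x).
\]
We have $|\p\Bb_\pm|\le CL$, so \eqref{eq:stable} with $B_x=0$ gives $e_\pm\ge-CL$. Compare $\Omega$ with the product of the restrictions of $\omega_\pm$ to $\Bb_\pm$. The variational principle gives
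\begin{equation}\label{eq:var}
e_++e_-\le\lambda(g_++g_-)+CL .
\end{equation}

To bound $g_\pm$, use one fixed filter with $\delta=\gamma$. Apply the bulk version of \eqref{eq:K} to $F=\Phi\mathbf 1_{\Bb_\pm}$. The differences $F_y-F_x$ are $O(1)$ on $O(L)$ pairs and $O(1/L)$ on $O(L^2)$ pairs, so $\|K_F^\pm\|\le CL$. Hence, up to $O(L)$, $g_\pm$ is the sum over $\Bb_\pm$ of the expectations of $\Phi_x(\overline{q_x}^\pm-\omega_\pm(q_x))$. By \eqref{eq:eig}, we can apply \eqref{eq:stable} to this family and to its negative. This gives $|g_\pm|\le C_1e_\pm+CL$. If $\lambda_0C_1\le1/2$, then \eqref{eq:var} yields $e_\pm\le CL$, and (i) follows.

For (ii), apply \eqref{eq:stable} on $\Bb_\pm$ to the family $\operatorname{sgn}(\varphi(B_x^\pm))B_x^\pm$. This gives $\sum_{\Bb_\pm}|\varphi(B_x^\pm)|\le CL$. Conclude with \eqref{eq:compare}.
\end{proof}

\section{The current algebra}\label{sec:alg}

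\begin{proof}[Proof of Propositions~\ref{prop:alg} and~\ref{prop:en}]
We proceed in six steps.

\textbf{Step 1.} (Commutator bounds) Say that an operator has \emph{size} $a$ if it equals $a\sum_xB_x$, where $(B_x)$ is almost local and $x$ ranges over $O(\ell^2)$ sites. Its norm is then at most $Ca\ell^2$.

Let $F,G$ have scale $\ell$. By \eqref{eq:K}, $[\hH,A_F]$ and $K_F$ have size $\ell^{-1}$. By \eqref{eq:shift} and \eqref{eq:L1}, taking the commutator with $A_F$, $Q_F$ or $K_F$ multiplies the size by $\ell^{-1}$. This proves Proposition~\ref{prop:en}(ii). Moreover, since $[Q_F,Q_G]=0$,
\begin{equation}\label{eq:AA}
[A_F,A_G]=[Q_G,K_F]-[Q_F,K_G]+[K_F,K_G]
\end{equation}
has size $\ell^{-2}$. Therefore
\begin{equation}\label{eq:triple}
\|[A_F,[A_F,A_G]]\|+\|[A_G,[A_F,A_G]]\|\le C/\ell .
\end{equation}

\textbf{Step 2.} (Energy) By \eqref{eq:K} and \eqref{eq:shift}, $[A_f,[\hH,A_f]]=\sum_xB_x(f)$, where
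\[
B_x(f)=\sum_{y,z}\big(f(y)-f(x)\big)\big(f(z)-f(x)\big)\,i[\overline{j_{xy}},\overline{q_z}].
\]
This vanishes unless $x$ is within distance $r$ of the support of $f$. So under the assumptions of Proposition~\ref{prop:en}(i), at most one $B_x(f_j)$ is non-zero for each $x$. The family $\sum_jB_x(f_j)/\max_j\|\nabla f_j\|_\infty^2$ is then self-adjoint and admissible, with bounds independent of the $f_j$. Its bulk versions annihilate $\Omega_\pm$, because by \eqref{eq:eig} they are sums of commutators of operators having $\Omega_\pm$ as an eigenvector. Lemma~\ref{lem:few}(ii) now proves Proposition~\ref{prop:en}(i).

\textbf{Step 3.} (Local form of the commutator) For $a,b\in\{1,2\}$, set
\[
k^a_x=\sum_y(y-x)_a\,k_{xy},\qquad [X_a,B_x]=\sum_y(y-x)_a[q_y,B_x],
\]
\[
\mu_x^{ab}=i[X_b,k_x^a]-i[X_a,k_x^b]+i\sum_y[k^a_y,k^b_x].
\]
The family $\mu^{ab}_x$ is admissible and self-adjoint. Insert \eqref{eq:K} and \eqref{eq:shift} in \eqref{eq:AA}, and use
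\[
F_y-F_x=\nabla F(x)\cdot(y-x)+O(|x-y|^2\ell^{-2}),\qquad \nabla F(y)=\nabla F(x)+O(|x-y|\ell^{-2}),
\]
and the same for $G$. The errors have size $\ell^{-3}$. Thus, in norm,
\begin{equation}\label{eq:local}
i[A_F,A_G]=\mathcal M+O(\ell^{-1}),\qquad \mathcal M=\sum_{x\in\square}\sum_{a,b}\p_aF(x)\,\p_bG(x)\,\mu_x^{ab}.
\end{equation}

\textbf{Step 4.} (Bulk averages) In this step we work in one of the two bulk systems and drop the superscript $\pm$. Let $s_x^{ab}=\omega(\mu_x^{ab})$, and let $\epsilon^{ab}$ be antisymmetric with $\epsilon^{12}=1$. We claim that for every square $Y$ of $R\times R$ sites,
\begin{equation}\label{eq:avg}
\sum_{x\in Y}s_x^{ab}=\sigma_\Hall\,\epsilon^{ab}R^2+O(R).
\end{equation}

By \eqref{eq:eig}, for every almost local $B$ and finitely supported $f$,
\begin{equation}\label{eq:QK}
\omega([Q_f,B])=\omega([K_f,B]).
\end{equation}
By \eqref{eq:L1}, this extends to polynomially bounded $f$, with the commutators summed term by term. Taking $f(x)=x_a$, the last two terms of $\mu^{ab}_x$ cancel in expectation, and
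\begin{equation}\label{eq:s}
s_x^{ab}=-i\sum_y\omega([k_x^a,k_y^b]).
\end{equation}
Up to $O(R)$, the left side of \eqref{eq:avg} therefore equals $-i\sum_{x,y\in Y}\omega([k_x^a,k_y^b])$, which is antisymmetric in $a,b$. It remains to treat $(a,b)=(1,2)$.

The Fourier transform of $w_1$ is $(1-\hw(E))/(iE)$, so $k_{xy}\Omega_\omega=-iH^{-1}j_{xy}\Omega_\omega$. Hence Definition~\ref{def:hall} reads
\begin{equation}\label{eq:sigmaK}
\sigma_\Hall=-i\,\omega([K_{\Lambda_1},K_{\Lambda_2}]).
\end{equation}
The double sum converges absolutely by \eqref{eq:L1}, since the terms of $K_{\Lambda_1}$ and $K_{\Lambda_2}$ lie along perpendicular lines. It is unchanged if we translate $\Lambda_1$ or $\Lambda_2$. Indeed, let $f$ be the characteristic function of a vertical line and $g$ a translate of $\Lambda_2$. Using \eqref{eq:QK} twice,
\[
\omega([K_f,K_g])=\omega([Q_f,K_g])=\sum_xf(x)\,\omega([q_x,Q_g])=0,
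\]
and the same holds with the axes exchanged.

Now let $f$ be the sum of the $R$ translates of $\Lambda_1$ that jump at the columns of $Y$, and $g$ the sum of the $R$ translates of $\Lambda_2$ that jump at its rows. By bilinearity, $-i\omega([K_f,K_g])=\sigma_\Hall R^2$. On the other hand, $f$ has slope $1$ on the vertical strip through $Y$ and is locally constant outside it. So the term of $K_f$ at $x$ is $k_x^1$ inside the strip and $0$ outside, except within distance $r+1$ of its sides. The same holds for $g$ and the horizontal strip. By \eqref{eq:s} and \eqref{eq:L1}, $-i\omega([K_f,K_g])=\sum_{x\in Y}s_x^{12}+O(R)$. This proves \eqref{eq:avg}.

\textbf{Step 5.} (The commutator is a scalar on $\Omega$) For $x\in\Bb_\pm$, let $s_x^{ab}$ be the number from Step 4 for $\omega_\pm$. Define
\[
\nu_x=\sum_{a,b}\big\|(\overline{\mu_x^{ab}}-s_x^{ab})\Omega\big\|^2 .
\]
By \eqref{eq:eig}, Lemma~\ref{lem:few}(ii) applies to $(\overline{\mu_x^{ab}}-s_x^{ab})^2$, so $\sum_x\nu_x\le CL$.

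We have $|1-\hw(E)|^2\le 2E/\delta$ for $E\ge0$. Since $[\mathcal M,[\hH,\mathcal M]]$ has size $\ell^{-4}$,
\[
\|(\mathcal M-\overline{\mathcal M})\Omega\|^2\le\delta^{-1}\langle\Omega,[\mathcal M,[\hH,\mathcal M]]\Omega\rangle\le C\ell^{-2}.
\]
Set $\varsigma'=\sum_{x,a,b}\p_aF(x)\p_bG(x)s_x^{ab}$. By the Cauchy--Schwarz inequality,
\[
\|(\overline{\mathcal M}-\varsigma')\Omega\|\le C\ell^{-2}\sum_{x\in\square}\sqrt{\nu_x}\le \frac C\ell\Big(\sum_{x\in\square}\nu_x\Big)^{1/2}.
\]
To evaluate $\varsigma'$, tile the lattice by squares of side $R=\lceil\sqrt\ell\,\rceil$. The tiles that meet both $\square$ and $\p U$ contain $O(\ell R)$ sites. On each tile, $\p_aF\p_bG$ varies by $O(R\ell^{-3})$. So \eqref{eq:avg} gives
\[
\varsigma'=\sigma_\Hall(H_+)\int_UdF\wedge dG+\sigma_\Hall(H_-)\int_{U^c}dF\wedge dG+O(\ell^{-1/2})=\varsigma+O(\ell^{-1/2}),
\]
where the last equality is Stokes' formula. Together with \eqref{eq:local}, this bounds the first term in Proposition~\ref{prop:alg}.

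\textbf{Step 6.} (Weyl relations) Let $Z=[A_F,A_G]$ and $T(t)=e^{-it(A_F+A_G)}e^{itA_F}e^{itA_G}$. For $0\le t\le1$, \eqref{eq:triple} gives
\[
T'(t)=T(t)\,e^{-itA_G}\,i\big(A_G-e^{-itA_F}A_Ge^{itA_F}\big)e^{itA_G}=T(t)\big(-tZ+O(\ell^{-1})\big).
\]
As $Z^*=-Z$, it follows that $W(F)W(G)=W(F+G)e^{-Z/2}+O(\ell^{-1})$. Finally, by the spectral theorem, $\|(e^{-Z/2}-e^{i\varsigma/2})\Omega\|\le\frac12\|(iZ-\varsigma)\Omega\|$. This bounds the second term.
\end{proof}

\section{Counting states}\label{sec:count}

We will place many non-commuting pairs of unitaries along the interface. The ground state may be strongly correlated between them, and the errors in Proposition~\ref{prop:alg} are not small when summed over all pairs. The next lemma is insensitive to both issues. We write $S(\rho)=-\Tr\rho\log\rho$.

\begin{lemma}\label{lem:ent}
Let $\su_j,\sv_j$, $1\le j\le M$, be unitaries on a finite-dimensional space, such that unitaries with different indices commute. Let $\Omega$ be a unit vector, and let $\rho$ be the uniform mixture of the vectors $\prod_j\su_j^{a_j}\sv_j^{b_j}\Omega$ over $a,b\in\{0,1\}^M$. Then
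\[
S(\rho)\ge\frac1{128}\sum_j|1-z_j|^2,\qquad z_j=\langle\su_j\sv_j\Omega,\ \sv_j\su_j\Omega\rangle .
\]
\end{lemma}

\begin{proof}
For a cube root of unity $\theta$, let $\Gamma_{j,\theta}=(1+\overline\theta\,\sv_j)/\sqrt6$. Summing over $\theta$, for any operator $B$,
\[
\sum\Gamma_{j,\theta}^*\Gamma_{j,\theta}=1,\qquad \sum\Gamma_{j,\theta}B\Gamma_{j,\theta}^*=\tfrac12(B+\sv_jB\sv_j^*),\qquad \sum\overline\theta\,\Gamma_{j,\theta}^*B\Gamma_{j,\theta}=\tfrac12\sv_j^*B .
\]
By the first identity, these operators define a measurement for each $j$. Consider the following experiment. Starting from $\Omega$, perform all $M$ measurements, with outcomes $\theta=(\theta_j)$. Then apply $\prod_j\su_j^{a_j}$, where $a\in\{0,1\}^M$ is uniform and independent of $\theta$. Then measure again, with outcomes $\theta'$.

Let $\rho_\theta$ be the state before the second measurement, given $\theta$ and averaged over $a$. By the second identity, $\EE\rho_\theta=\rho$. Holevo's theorem \cite{Hol73} bounds the mutual information between the label of a state and the outcome of a measurement by the entropy of the average state. With the concavity of $S$, it gives
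\[
S(\rho)\ge\EE S(\rho_\theta)\ge I(a;\theta'\,|\,\theta)=I(a;\theta,\theta')\ge\sum_jI(a_j;\theta_j,\theta_j').
\]
The last two steps use that $a$ is independent of $\theta$ and that the $a_j$ are independent.

The operations with index other than $j$ do not affect the law of $(a_j,\theta_j,\theta_j')$. By the third identity and its adjoint,
\[
\EE\big[\,\overline{\theta_j}\theta_j'\,\big|\,a_j\big]=\tfrac14\langle\Omega,\sv_j^*\su_j^{-a_j}\sv_j\su_j^{a_j}\Omega\rangle .
\]
This equals $1/4$ if $a_j=0$ and $z_j/4$ if $a_j=1$. So the two conditional laws of $(\theta_j,\theta_j')$ are at total variation distance at least $|1-z_j|/8$. Each is at half that distance from their average, and Pinsker's inequality gives $I(a_j;\theta_j,\theta_j')\ge|1-z_j|^2/128$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Take $\delta=\gamma$ and $\ell_0\le\ell\le c_0L$, with $\ell_0$ large and $c_0$ small.

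\textbf{Step 1.} (Cells) Choose at least $cL/\ell$ points $x_j\in\p U$ at mutual distance at least $10\ell$, and let $\square_j$ be the square of side $2\ell$ centered at $x_j$. Since $\sum\nu_x\le CL$, at least half of these squares satisfy $\sum_{x\in\square_j}\nu_x\le C\ell$. We keep only those. Their number $M$ is comparable to $L/\ell$.

Fix smooth functions $f,g$ supported in the unit disk, with $\sigma\int f(t,0)\,\p_1g(t,0)\,dt=\pi$. Let $f_j,g_j$ be their copies dilated by $\ell$, centered at $x_j$, and rotated so that the first axis is the oriented tangent to $\p U$. If $c_0$ is small, then $\sigma\oint f_j\,dg_j\in[\pi/2,3\pi/2]$.

\textbf{Step 2.} (Unitaries) Let $A_j$ and $A_j'$ be the conditional expectations of $A_{f_j}$ and $A_{g_j}$ onto $\mathcal A_{x_j,3\ell}$ with respect to the normalized trace. Since $(\overline{q_x})$ is almost local, for every $p$,
\begin{equation}\label{eq:trunc}
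\|A_j-A_{f_j}\|+\|[\hH,A_j-A_{f_j}]\|\le C_p\ell^{-p},
\end{equation}
and likewise for $A_j'$. Set $\su_j=e^{iA_j}$ and $\sv_j=e^{iA_j'}$. These conserve the number of particles, and those with different indices commute. By Proposition~\ref{prop:alg},
\[
z_j=\exp\Big(-i\sigma\oint f_j\,dg_j\Big)+O(\ell^{-1/2}).
\]
So $|1-z_j|\ge1$ if $\ell_0$ is large, and the state $\rho$ of Lemma~\ref{lem:ent} has $S(\rho)\ge M/128$.

\textbf{Step 3.} (Energy) No term of $\hH$ meets two of the disks supporting the $A_j,A_j'$. So the energy of $\prod_j\su_j^{a_j}\sv_j^{b_j}\Omega$ above $E_0$ is the sum of those of the vectors $\su_j^{a_j}\sv_j^{b_j}\Omega$. By \eqref{eq:trunc}, Duhamel's formula and $\|[\hH,A_{f_j}]\|+\|[\hH,A_{g_j}]\|\le C\ell$, replacing $\su_j,\sv_j$ by $W(f_j),W(g_j)$ changes this energy by $O(\ell^{-1})$.

Now expand to second order. The first-order terms vanish because $\Omega$ is an eigenvector, and the remainder is $O(\ell^{-1})$ by Proposition~\ref{prop:en}(ii). The energy of $W(a_jf_j)W(b_jg_j)\Omega$ above $E_0$ is therefore
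\[
\tfrac12\DD(a_jf_j+b_jg_j)+O(\ell^{-1}).
\]
Summing over $j$ with Proposition~\ref{prop:en}(i) gives $\Tr\rho(\hH-E_0)\le C_2L/\ell^2$.

\textbf{Step 4.} (Conclusion) Let $E=1000\,C_2L/\ell^2$, and let $\Pi_E$ be the spectral projection of $\hH$ onto $[E_0,E_0+E]$. By Markov's inequality, $\Tr\rho(1-\Pi_E)\le10^{-3}$. Replacing $\rho$ by its two diagonal blocks with respect to $\Pi_E$ does not decrease the entropy. The first block has rank at most $\mathcal N(E)$, and the second has rank at most $4^M$. Hence
\[
M/128\le S(\rho)\le\log2+\log\mathcal N(E)+10^{-3}M\log4 .
\]
If $c_0$ is small then $M$ is large, and $\log\mathcal N(E)\ge M/200\ge c\sqrt{LE}$. As $\ell$ ranges over $[\ell_0,c_0L]$, $E$ covers an interval $[C/L,cL]$.
\end{proof}

\section{Comparison with the chiral boson}\label{sec:boson}

For the exact constant we use Gaussian displacements. Write $\zeta=(a_n,b_n)_{n\le n_0}\in\R^{2n_0}$, and $[\zeta,\zeta']=\sum_n(a_nb_n'-b_na_n')$. A \emph{Weyl system} is a strongly continuous family of unitaries with
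\[
\pi(\zeta)\pi(\zeta')=e^{i[\zeta,\zeta']/2}\pi(\zeta+\zeta').
\]
Given $N_1,\dots,N_{n_0}>0$, let $\EE$ be the average over independent centered Gaussians $a_n,b_n$ of variance $N_n$. Let $\rho_{\rm th}$ be the product of thermal oscillator states with mean occupations $N_n$. Its entropy is $\sum_n\mathsf g(N_n)$, where $\mathsf g(N)=(N+1)\log(N+1)-N\log N$.

\begin{lemma}\label{lem:GHM}
Let $f\ge0$ be continuous and concave on $[0,1]$, with $f(0)=0$. For every Weyl system $\pi$ and unit vector $\Psi$,
\[
\Tr f\big(\EE\,|\pi(\zeta)\Psi\rangle\langle\pi(\zeta)\Psi|\big)\ge\Tr f(\rho_{\rm th}).
\]
\end{lemma}

\begin{proof}
Giovannetti--Holevo--Mari \cite{GHM15} proved that for any multimode gauge-covariant Gaussian channel and any such $f$, the trace of $f$ of the output is minimized when the input is the vacuum. Applied to the additive noise channel, this is the claim when $\pi$ is the irreducible Weyl system $\pi_0$.

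In general, $\pi$ is a multiple of $\pi_0$ by the Stone--von Neumann theorem. Let $\varrho$ be the reduced density matrix of $\Psi$ on the space of $\pi_0$. The state in the lemma has the same non-zero eigenvalues as the Gram operator with kernel $\Tr(\varrho\,\pi_0(\zeta)^*\pi_0(\zeta'))$, acting on $L^2$ of the Gaussian measure. This operator is affine in $\varrho$, and $\Tr f$ is concave. So it suffices to treat pure $\varrho$, which is the irreducible case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Fix $n_0$ and $D'>D$, and set $v'=D'/|\sigma|$. By Definition~\ref{def:drude} and \eqref{eq:DD}, we can choose $\delta$ so that for all large $L$ and $n\le n_0$,
\begin{equation}\label{eq:Dprime}
\DD(F_n)+\DD(G_n)\le 4\pi^2n^2D'/P .
\end{equation}
Define
\[
F^\zeta=\sum_{n\le n_0}\frac{a_nF_n+\operatorname{sgn}(\sigma)\,b_nG_n}{\sqrt{\pi n|\sigma|}},\qquad \rho_L=\EE\,|W(F^\zeta)\Omega\rangle\langle W(F^\zeta)\Omega| .
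\]
Since $\oint F_n\,dG_n=\pi n$ and all other pairings vanish, $\sigma\oint F^\zeta dF^{\zeta'}=[\zeta,\zeta']$.

\textbf{Step 1.} (Energy) Expand $W(F^\zeta)^*\hH W(F^\zeta)$ to third order. By Proposition~\ref{prop:en}(ii), the remainder is $O(|\zeta|^4L^{-2})$. The odd terms have zero Gaussian average. With \eqref{eq:Dprime},
\begin{equation}\label{eq:energy}
P\,\Tr\rho_L(\hH-E_0)=\frac P2\,\EE\,\DD(F^\zeta)+O(L^{-1})\le\sum_{n\le n_0}2\pi v'nN_n+O(L^{-1}).
\end{equation}

\textbf{Step 2.} (An exact Weyl system) Let $\mathcal H$ be the Fock space over $\Bb$. On $L^2(\R^{2n_0};\mathcal H)$, the formula
\[
(\pi(\zeta)\Psi)(\xi)=e^{i[\xi,\zeta]/2}\,\Psi(\xi+\zeta)
\]
defines a Weyl system. Let $\phi_R$ be the $L^2$-normalized characteristic function of the ball of radius $R$. Define an isometry $\mathcal V$ from $\mathcal H$ to this space by $(\mathcal V\psi)(\xi)=\phi_R(\xi)W(F^\xi)\psi$. By Proposition~\ref{prop:alg}, for fixed $\zeta$ and uniformly in $\xi$,
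\[
\big(\mathcal VW(F^\zeta)\Omega\big)(\xi)=\phi_R(\xi)\Big(e^{i[\xi,\zeta]/2}\,W(F^{\xi+\zeta})\Omega+O(L^{-1/2})\Big).
\]
Therefore
\[
\limsup_{L\to\infty}\big\|\mathcal VW(F^\zeta)\Omega-\pi(\zeta)\mathcal V\Omega\big\|\le\|\phi_R(\cdot+\zeta)-\phi_R\|_{L^2}.
\]
Let $\rho_{L,R}=\EE\,|\pi(\zeta)\mathcal V\Omega\rangle\langle\pi(\zeta)\mathcal V\Omega|$. By dominated convergence,
\begin{equation}\label{eq:close}
\lim_{R\to\infty}\limsup_{L\to\infty}\|\mathcal V\rho_L\mathcal V^*-\rho_{L,R}\|_1=0 .
\end{equation}

\textbf{Step 3.} (Entropy) For $K\ge1$, the function $f_K(t)=\min(-t\log t,Kt)$ is concave and $K$-Lipschitz on $[0,1]$. By Lidskii's inequality, $\Tr f_K$ is $K$-Lipschitz in trace norm. Lemma~\ref{lem:GHM} applies to $\rho_{L,R}$, so \eqref{eq:close} gives
\[
\liminf_{L\to\infty}S(\rho_L)\ge\liminf_{L\to\infty}\Tr f_K(\rho_L)\ge\Tr f_K(\rho_{\rm th}).
\]
Letting $K\to\infty$, we get $\liminf_LS(\rho_L)\ge\sum_n\mathsf g(N_n)$.

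\textbf{Step 4.} (Conclusion) The state $\rho_L$ has the same number of particles as $\Omega$. By the Gibbs variational principle and \eqref{eq:energy},
\[
\liminf_{L\to\infty}\log\Tr e^{-\beta P(\hH-E_0)}\ge\sum_{n\le n_0}\big(\mathsf g(N_n)-2\pi\beta v'nN_n\big).
\]
For $t>0$, the maximum of $\mathsf g(N)-tN$ is $-\log(1-e^{-t})$. Optimizing each $N_n$, and then letting $D'\downarrow D$ and $n_0\to\infty$, gives \eqref{eq:main}.
\end{proof}

\appendix

\section{Locality estimates}\label{app:loc}

We use three standard estimates. For all $p,n$ there are $p',C$ such that
\begin{gather}
\|BB'\|_{x,p}\le C\|B\|_{x,p}\|B'\|_{x,p},\qquad \|[B,B']\|_{x,p}\le C(1+|x-y|)^{-n}\|B\|_{x,p'}\|B'\|_{y,p'},\label{eq:L1}\\
\|\tau_t(B)\|_{x,p}\le C(1+|t|)^{p'}\|B\|_{x,p'} .\label{eq:L2}
\end{gather}
The bounds \eqref{eq:L1} follow by approximating $B,B'$ with local observables, since even observables with disjoint supports commute. The bound \eqref{eq:L2} is the Lieb--Robinson estimate \cite{NSY18}. It holds uniformly for $\hH$ and $H_\pm$.

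A family is \emph{admissible} if it is obtained from $q_x$, $h_x$ and $1$ (all set to zero outside $\Bb$) by finitely many of the following operations:
\begin{itemize}
\item products, and linear combinations with bounded coefficients that may depend on $x$;
\item $B_x\mapsto\int f(t)\tau_t(B_x)\,dt$, where $f$ is bounded and decays faster than any power;
\item $(B_x,B_x')\mapsto\sum_yc(x,y)[B'_y,B_x]$, where $|c(x,y)|\le C(1+|x-y|)^n$ for some $n$.
\end{itemize}
The number of operations and the bounds on the coefficients must not depend on $L$. The bulk version $B_x^\pm$ is obtained by the same operations from $q_x$, $h_x^\pm$ and the dynamics $\tau^\pm_t$ of $H_\pm$.

\begin{lemma}\label{lem:compare}
An admissible family and its bulk versions are almost local, uniformly in $L$, and satisfy \eqref{eq:compare}.
\end{lemma}

\begin{proof}
Almost locality follows from \eqref{eq:L1} and \eqref{eq:L2}. Fix a sign. Let $d(x)$ be the distance from $x$ to the set of sites that are exceptional or outside $\Bb_\pm$, and set $\epsilon_x=L^{-1}+(1+d(x))^{-3}$. A nearest such site to $x\in\Bb_\pm$ is exceptional or adjacent to $\Bb_\pm$, and there are $O(L)$ of those. So $\sum_{x\in\Bb_\pm}\epsilon_x\le CL$. It thus suffices to show that
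\[
\|B_x-B_x^\pm\|_{x,p}\le C_p\,\epsilon_x\qquad\text{for all $x$ and $p$}.
\]

This holds for $q_x$, $h_x$ and $1$. It is preserved by the first and third operations, by \eqref{eq:L1} and the inequality $\epsilon_y\le(1+|x-y|)^3\epsilon_x$. For the second operation, use Duhamel's formula
\[
\tau_t(B)-\tau_t^\pm(B)=\int_0^t\tau_{t-t'}\big(i[\hH-H_\pm,\tau^\pm_{t'}(B)]\big)\,dt' .
\]
The terms $h_y-h_y^\pm$ vanish for $|y-x|<d(x)$. The gate contributes $O(1/L)$, by \eqref{eq:shift} and $|\nabla\Phi|\le C/L$. So the commutator is $O(\epsilon_x)$ in each norm $\|\cdot\|_{x,p}$, up to a power of $1+|t'|$. The decay of $f$ absorbs these powers.
\end{proof}

\section{Weakly interacting band insulators are stable}\label{app:stable}

Let $H_0=\sum h_x^0$ be the second quantization of a periodic finite-range one-particle operator $\mathsf h$ with $0\notin\operatorname{Spec}(\mathsf h)$, and let $\omega_0$ be its Fermi sea. The case $\mathsf h=1$ is the vacuum. Let $H_\kappa=H_0+\kappa H_1$, where $H_1$ is any periodic Hamiltonian.

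We use the following known facts. For small $|\kappa|$, the gap of $H_\kappa$ on large tori stays open uniformly \cite{DRS19,Has19}. By quasi-adiabatic continuation \cite{BMNS12,NSY18}, the ground states converge to a gapped ground state $\omega_\kappa=\omega_0\circ\alpha_\kappa$. Here $\alpha_\kappa$ is the flow, run for time $\kappa$, of a uniformly almost local generator. Such flows preserve almost locality, and they move almost local families by $O(\kappa)$ in every norm $\|\cdot\|_{x,p}$. The Hall conductance does not depend on $\kappa$ \cite{GMP17,KS20}.

\begin{lemma}
For small $|\kappa|$, $(H_\kappa,\omega_\kappa)$ is an insulator in the sense of Definition~\ref{def:ins}.
\end{lemma}

\begin{proof}
Only \eqref{eq:stable} remains to be shown. The argument adapts the relative bounds of \cite{DRS19,Has19} and the doubling trick of \cite{Has19}.

\textbf{Step 1.} (Reduction to a Fock vacuum) After applying $\alpha_\kappa$, the state is $\omega_0$ and the terms of the Hamiltonian are $h_x^0+\kappa u_x$. The family $(u_x)$ is almost local, uniformly in $\kappa$, and we take $u_x=0$ if $\kappa=0$. Since $\omega_0$ is stationary for both Hamiltonians,
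\begin{equation}\label{eq:stat}
\sum_x\omega_0([u_x,B])=0\qquad\text{for all almost local }B.
\end{equation}

Add a second copy of the fermions with one-particle operator $-\mathsf h$, and extend all states by its Fermi sea. With $\sP=\mathbf 1_{(-\infty,0)}(\mathsf h)$, the unitary
\[
\begin{pmatrix}\sP&1-\sP\\ 1-\sP&\sP\end{pmatrix}
\]
conjugates $\mathsf h\oplus(-\mathsf h)$ to $(-|\mathsf h|)\oplus|\mathsf h|$. It equals $e^{i\pi\mathsf Q}$ for a projection $\mathsf Q$ with exponentially decaying kernel, so its second quantization preserves almost locality. After a particle-hole transformation in the first component, $\omega_0$ becomes the Fock vacuum $\Omega_0$, and $H_0$ becomes the second quantization of $|\mathsf h|\oplus|\mathsf h|^T\ge\gamma_0>0$. From now on, observables need only be even.

Let $\sn_y$ be the number of particles at $y$ in this picture, and $\sn_Y=\sum_{y\in Y}\sn_y$. The kernel of $|\mathsf h|$ decays exponentially, so restricting it to $Y$ costs $O(|\p Y|)$. Hence
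\begin{equation}\label{eq:free}
\sum_{x\in Y}(\varphi-\omega_0)(h_x^0)\ge\gamma_0\,\varphi(\sn_Y)-C|\p Y| .
\end{equation}

\textbf{Step 2.} (Families that annihilate the vacuum) Let $\mathcal R_S$ be the partial vacuum expectation over the sites of $S$, and $\Pi_S$ the projection onto states with no particles in $S$. For even $B$, we have $(\mathcal R_SB)\Omega_0=\Pi_SB\Omega_0$.

Let $(B_x)$ be self-adjoint and almost local, with $B_x\Omega_0=0$. Let $B_{x,R}$ be the partial expectation of $B_x$ over the sites outside the disk $S_R$ of radius $R$ around $x$, and set $B_{x,-1}=0$. The difference $\Delta_R=B_{x,R}-B_{x,R-1}$ is self-adjoint, is supported in $S_R$, and annihilates $\Omega_0$. Therefore
\[
\pm\Delta_R\le\|\Delta_R\|(1-\Pi_{S_R})\le C_p(1+R)^{-p}\,\sn_{S_R}.
\]
Summing over $R\ge0$ and over $x\in Y$,
\begin{equation}\label{eq:rel}
\sum_{x\in Y}|\varphi(B_x)|\le C\varphi(\sn_Y)+C|\p Y| .
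\end{equation}

\textbf{Step 3.} (The perturbation) Enumerate $Y=\{y_1,y_2,\dots\}$, let $Y_j=\{y_1,\dots,y_{j-1}\}$, and set
\[
T_j=\sum_{x\in\Z^2}\mathcal R_{Y_j}(1-\mathcal R_{y_j})u_x .
\]
This operator is self-adjoint and almost local around $y_j$. By telescoping, in norm,
\[
\sum_jT_j=\sum_x(u_x-\mathcal R_Yu_x)=\sum_{x\in Y}\big(u_x-\omega_0(u_x)\big)+O(|\p Y|).
\]
Moreover $T_j\Omega_0=\Pi_{Y_j}\sum_x(1-\Pi_{y_j})u_x\Omega_0=0$. Indeed, since $(1-\Pi_{y_j})\Omega_0=0$, for every local $B$,
\[
\sum_x\omega_0\big(B(1-\Pi_{y_j})u_x\big)=\sum_x\omega_0\big([B(1-\Pi_{y_j}),u_x]\big)=0
\]
by \eqref{eq:stat}. So \eqref{eq:rel} applies to the $T_j$. With \eqref{eq:free}, for any family $(B_x)$ as in Step 2,
\[
\sum_{x\in Y}(\varphi-\omega_0)(h_x^0+\kappa u_x-\varepsilon B_x)\ge\big(\gamma_0-C|\kappa|-C'\varepsilon\big)\varphi(\sn_Y)-C''|\p Y| ,
\]
where $C$ does not depend on $(B_x)$. This gives \eqref{eq:stable} for small $|\kappa|$ and $\varepsilon$.
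\end{proof}

\end{document}
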